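\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}
\newtheorem{exam}[prop]{Example}

\def\ra{\rightarrow}
\def\bA{{\mathbb A}}
\def\bG{{\mathbb G}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}}
\def\Ad{{\mathbf A}}
\def\cO{{\mathcal O}}
\def\cK{{\mathcal K}}
\def\fp{{\mathfrak p}}
\def\fm{{\mathfrak m}}
\def\sH{{\mathsf H}}
\def\sN{{\mathsf N}}
\def\Sym{\mathrm{Sym}}
\def\Pic{\mathrm{Pic}}
\def\Aut{\mathrm{Aut}}
\def\GL{\mathrm{GL}}
\def\rk{\mathrm{rk}}
\def\vol{\mathrm{vol}}
\def\hgt{\mathrm{ht}}

\title[Points of fixed degree on flag varieties]{Points of fixed degree on flag
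varieties and the Batyrev--Manin conjecture for symmetric powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $d$, we prove the Batyrev--Manin conjecture for anticanonical heights
on the $d$-th symmetric power of all but finitely many split flag varieties over
a number field. The leading constant is a sum of Peyre's constants over the
extensions of degree $d$. For $\bP^n$ it suffices that
$n>20\lceil\log_2 d\rceil$, whereas earlier results required $n$ to grow linearly
with $d$. For $d=2$ we cover all groups of rank at least three.
\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

Let $X$ be a smooth Fano variety of dimension at least three over a number field
$F$. Fix an adelic metric on $-K_X$ and put $\rho=\rk\,\Pic(X)$. A closed point
$P\in X$ of degree $d$ is an $F$-rational point of $\Sym^dX$, and its height
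$\sH(P)$, taken relative to the residue field $F(P)$, is an anticanonical height
on $\Sym^dX$. The conjecture of Batyrev and Manin \cite{BM}, with a thin
exceptional set as in \cite{Pey03}, predicts that outside a thin subset of
$(\Sym^dX)(F)$ the number of points of height at most $B$ is asymptotic to
$$
c\,B\log(B)^{\rho-1},\qquad c>0.
$$

Sorting the points by residue field suggests a value for $c$. For many $X$ we
know Manin's conjecture over each extension $K/F$, with Peyre's constant $c(X_K)$
\cite{FMT}, \cite{Pey95}, and we would like to add up these formulas. There are
two obstacles. First, we need bounds which decay with $K$ faster than the number
of fields grows, although the true order of growth is unknown for $d\ge 6$.
Second, the sum can give the wrong answer. By \cite{MV}, a single line in $\bP^n$
carries $\gg B^{(d+1)/(n+1)}$ points of degree $d$. Thus for $d>n$ we have to
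find the accumulating subvarieties of $\Sym^d\bP^n$, and then count points which
form a vanishing proportion of the total.

For $X=\bP^n$ the summation was carried out over $\bQ$ by Schmidt for $d=2$
\cite{Sch95a} and by Gao for $n>d$ \cite{Gao}. Over any $F$ it was done by
Widmer, roughly for $n>5d/2+4$ \cite{Wid}, and by Guignard in further cases, such
as $d$ prime and $n>d+2$ \cite{Gui}. These ranges are all linear in $d$.
Symmetric squares of $\bP^2$ and of certain quadric surfaces, where an extra
logarithm appears, are treated in \cite{LR} and \cite{BDLPR}. The latter paper
sets up the problem for quadratic points on Fano varieties in general, and
identifies uniformity in $K$ as the missing ingredient. We know of no earlier
result in dimension at least three for a variety other than $\bP^n$. We prove:

\begin{theo}
\label{theo:flag}
Let $d\ge2$ and $m=\lceil\log_2d\rceil$. Let $X$ be a generalized flag variety of
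a split adjoint semi-simple group $G_0$ over $F$, with $G_0$ acting faithfully.
Assume one of the following:
\begin{enumerate}
\item $\rk\,G_0>20m^2$;
\item $X=\bP^n$, or more generally $X$ is a Grassmannian of subspaces of
codimension $n$, and $n>20m$;
\item $d=2$ and $\rk\,G_0\ge3$.
\end{enumerate}
Then there is a dense Zariski open $W\subset\Sym^dX$ such that the number of
closed points $P\in X$ of degree $d$ with $P\in W$ and $\sH(P)\le B$ is
asymptotic to
$$
\Bigl(\sum_{[K:F]=d}\frac{c(X_K)}{\#\Aut(K/F)}\Bigr)B\log(B)^{\rho-1},
\qquad B\ra\infty.
$$
The sum, taken over isomorphism classes of extensions, converges.
\end{theo}

The remaining rational points of $\Sym^dX$ form a thin set. So for each $d$ the
conjecture holds for all but finitely many split flag varieties; the cases of
small rank remain open. The set $W$ is explicit. For $\bP^n$ with
$20m<n<d-1$, it consists of the $d$-tuples in an affine chart whose projections
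to any $m$ coordinates admit interpolation of $3m$-jets by polynomials of degree
at most $7m$.

Theorem~\ref{theo:flag} is a special case of Theorem~\ref{theo:main}, on
equivariant compactifications of unipotent groups. The asymptotic formula over a
single field is taken from the literature, and our contribution is a summable
upper bound. The group action reduces this bound to a count of elements of $K$ in
adelic boxes, where each coordinate on the abelianization gives a saving. The
saving is limited by the height of that coordinate, which may be very small
compared with the discriminant. We therefore order the fields by the least height
of a point in general position in $\bA^m$, and count them by the determinant
method.

Section~\ref{sect:general} fixes notation and introduces the interpolation
condition. In Section~\ref{sect:equi} we state the general theorem and deduce
Theorem~\ref{theo:flag}. Section~\ref{sect:fields} deals with boxes and number
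fields, and Section~\ref{sect:volumes} with adelic volumes. The proof is
completed in Section~\ref{sect:count}.

\section{Generalities}
\label{sect:general}

We fix $F$ and $d\ge2$, and put $m=\lceil\log_2d\rceil$, $f=[F:\bQ]$ and $k=df$.
The letter $K$ runs over the isomorphism classes of extensions of $F$ of degree
$d$. We write $\Delta_K$ for the absolute value of the discriminant of $K/\bQ$,
and $\Ad_K$ for the adeles. The {\em conjugates} of a $K$-point are its images
under the $d$ embeddings $K\ra\bar F$ over $F$.

For a place $w$ of $K$, let $|\cdot|_w$ be the module of $K_w$, so that the
product formula holds, and let $\|\cdot\|_w$ be the maximum norm. For finite $w$,
let $q_w$ be the size of the residue field, and give $\cO_w$ volume one. For
infinite $w$, put $q_w=2$ and use Lebesgue measure. The naive height of
$y\in K^n$ is
$$
H_K(y)=\prod_w\max(1,\|y\|_w),
$$
and $\hgt$ denotes the corresponding absolute logarithmic height. Implied
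constants may depend on $F$, $d$, $\epsilon$, and on $X$ with its additional
structures. They do {\em not} depend on $K$ unless this is indicated.

Suppose that $X$ is smooth, projective and rational, with $-K_X$ big and
$\dim X\ge3$. Then $X^d\ra\Sym^dX$ is \'etale in codimension one, and $\Sym^dX$
is $\bQ$-factorial of Picard rank $\rho$. It is terminal by the Reid--Tai
criterion. The invariants of the Batyrev--Manin conjecture for its anticanonical
class are therefore $a=1$ and $b=\rho$ \cite[Section 2]{HTT}. A rational point of
$\Sym^dX$ which is not a closed point of $X$ lifts to
$\Sym^iX\times\Sym^{d-i}X$ for some $0<i<d$. Such points form a thin set.

\begin{defi}
\label{defi:spread}
Let $\Sigma\subset\bA^m$ be a set of $d$ distinct points over an algebraically
closed field of any characteristic, with ideal $I_\Sigma$. We say that
{\em degree $r$ separates $t$-jets} on $\Sigma$ if every polynomial is congruent
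modulo $I_\Sigma^{t+1}$ to one of degree at most $r$. We call $\Sigma$
{\em spread} if degree $7m$ separates $3m$-jets. A point of $K^m$, or a closed
point of $\bA^m_F$, is spread if its conjugates form a spread set of $d$ distinct
points.
\end{defi}

Given $d$ points, form the {\em Taylor matrix}. Its columns are indexed by the
monomials of degree at most $7m$, and list their Taylor coefficients of order at
most $3m$ at each point. The entries are integral polynomials in the coordinates
of the points. The rows are independent exactly when the points are distinct and
form a spread set. In particular, this is an open condition.

\begin{lemm}
\label{lemm:spread}
Spread sets exist. On a spread set, degree $7mj$ separates $3mj$-jets for every
$j\ge1$.
\end{lemm}

\begin{proof}
Since $d\le2^m$, we may take $\Sigma\subset\{0,1\}^m$. Put
$g_i=z_i^2-z_i\in I_\Sigma$. The polynomial ring is spanned by the products
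$g^az^b$ with $a\in\bZ_{\ge0}^m$ and $b\in\{0,1\}^m$. Those with $|a|>3m$ lie in
$I_\Sigma^{3m+1}$, and the others have degree at most $7m$.

Next suppose that degree $r_i$ separates $t_i$-jets, for $i=1,2$. Let
$x\in\Sigma$, and let $\phi$ be a monomial in $z-x$ of degree $t\le t_1+t_2$.
Write $\phi=\phi_1\phi_2$ with $\deg\phi_i\le t_i$. Choose $p_i$ of degree at
most $r_i$ which is congruent to $\phi_i$ modulo $\fm_x^{t_i+1}$ and lies in
$\fm_{x'}^{t_i+1}$ for the other $x'\in\Sigma$. Then $p_1p_2\equiv\phi$ modulo
$\fm_x^{t+1}$, and $p_1p_2\in\fm_{x'}^{t_1+t_2+1}$. By descending induction on
$t$, these products span the $(t_1+t_2)$-jets on $\Sigma$. The second assertion
follows by induction on $j$.
\end{proof}

\section{Equivariant geometry}
\label{sect:equi}

\begin{defi}
\label{defi:type}
Let $U$ be a unipotent group over $F$ on which $M=(\GL_e)^l$ acts by
automorphisms $u\mapsto u^g$. Let
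$$
\pi=(\pi_1,\ldots,\pi_l):U\ra(\bG_a^e)^l
$$
be a surjective homomorphism with $\pi_j(u^g)=\pi_j(u)g_j$. The group
$G=M\ltimes U$ acts on $U$ on the right, by $u\cdot(g,u')=u^gu'$. A smooth
projective $G$-equivariant compactification $X$ of $U$ is {\em of type $(e,l)$}
if the components $D_\alpha$ of $X\setminus U$ are geometrically irreducible.
\end{defi}

Since $U$ is an affine space, the $D_\alpha$ form a basis of $\Pic(X_K)$ for
every $K$. There are $\rho$ of them.

\begin{prop}
\label{prop:flag}
A generalized flag variety of a split adjoint group $G_0$ of rank $l$, acting
faithfully, is of type $(1,l)$. A Grassmannian of subspaces of codimension $n$ is
also of type $(n,1)$.
\end{prop}

\begin{proof}
Write $X=Q\backslash G_0$. Let $U$ be the unipotent radical of an opposite
parabolic subgroup, and $M$ a split maximal torus in the common Levi subgroup.
Then $U$ is the open cell, and the boundary consists of Schubert divisors. Choose
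simple roots for which the roots of $U$ are positive, and mark those which are
roots of $U$. By faithfulness, every component of the Dynkin diagram has a marked
node.

For a simple root $\gamma$, let $\beta_\gamma$ be the sum of the simple roots
along a shortest path from $\gamma$ to the set of marked nodes. This is a root
involving exactly one marked node, with coefficient one. Hence projection to the
root groups of the $\beta_\gamma$ is a surjective homomorphism
$\pi:U\ra\bG_a^l$. If the simple roots are ordered by distance from the marked
nodes, the matrix expressing the $\beta_\gamma$ in terms of them is
unitriangular. So the $\beta_\gamma$ form a basis of the root lattice, and they
identify $M$ with $\bG_m^l$.

For the Grassmannian, $U$ is the cell of row spaces of matrices $(1\mid A)$,
where $A$ has $n$ columns. Let $\GL_n$ act by $A\mapsto Ag$, and let $\pi(A)$ be
the first row of $A$.
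\end{proof}

\begin{exam}
A smooth quadric of dimension at least three containing a linear space $\bP^e_F$,
with $e\ge1$, is of type $(e,1)$. Here $U$ is a quadratic space of Witt index at
least $e$, and $\pi$ is the projection to an isotropic summand. A smooth
projective toric compactification of $\bA^l$ to which the translations extend is
of type $(1,l)$. A product of varieties of types $(e,l)$ and $(e,l')$ is of type
$(e,l+l')$.
\end{exam}

\begin{defi}
\label{defi:general}
Let $X$ be of type $(e,l)$, with $el\ge m$. A cycle $u_1+\cdots+u_d$ of geometric
points of $U$ is {\em general} if
\begin{itemize}
\item any $m$ of the $el$ coordinates of $\pi$ map the $u_i$ to a spread set of
$d$ distinct points;
\item in case $e\ge d-1$, the points $\pi_j(u_1),\ldots,\pi_j(u_d)$ are affinely
independent, for each $j$.
\end{itemize}
A point $u\in U(K)$ is general if its conjugates form a general cycle. This
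forces $F(u)=K$.
\end{defi}

Each of these conditions is open, nonempty and symmetric on $U^d$. The general
cycles thus form a dense open subset $W\subset\Sym^dX$.

\begin{theo}
\label{theo:main}
Let $X$ be of type $(e,l)$, with an adelic metric on $-K_X$. Assume that either
\begin{itemize}
\item[(A)] $el>20m\lceil m/e\rceil$; or
\item[(B)] $e\ge d-1$ and $el>(d+2)/2$.
\end{itemize}
Then $\sum_Kc(X_K)$ converges. For any set $\cK$ of extensions of degree $d$, the
number of closed points $P\in W$ with $F(P)\in\cK$ and $\sH(P)\le B$ is
$$
\Bigl(\sum_{K\in\cK}\frac{c(X_K)}{\#\Aut(K/F)}+o(1)\Bigr)B\log(B)^{\rho-1},
\qquad B\ra\infty.
$$
\end{theo}

By Proposition~\ref{prop:flag}, cases (1) and (2) of Theorem~\ref{theo:flag} fall
under (A), and case (3) falls under (B). Through the choice of $\cK$ one may also
prescribe the Galois group or the local behavior of the residue field.

\section{Number fields}
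\label{sect:fields}

Let $r=(r_w)$ be a family with $r_w\in q_w^{\bZ_{\ge0}}$, and $r_w=1$ for almost
all places $w$ of $K$. It defines the {\em box}
$$
\Lambda(r)=\{x\in K\mid |x|_w\le r_w\text{ for all }w\},
$$
of {\em size} $R=\prod_wr_w$. The first estimate below is an arithmetic form of
Clifford's theorem; compare \cite{Gro} and \cite{FHM}. The inequality between
successive minima behind it appears for orders in \cite{BSTTTZ}; see \cite{Vem}
for generalizations.

\begin{lemm}
\label{lemm:box}
With this notation:
\begin{enumerate}
\item $\#\Lambda(r)\ll R\min(R,\Delta_K^{1/2})^{-1/2}$;
\item if $\Lambda(r)$ spans $K$ over $F$, then
$\#\Lambda(r)\ll R\Delta_K^{-1/2}$;
\item in a suitable $\bQ$-basis of $K$, the elements of $\Lambda(r)$ have
integral coordinates which are $O(R^{1/k})$;
\item $K$ has a $\bQ$-basis of algebraic integers all of whose complex conjugates
are $O(\Delta_K^{1/k})$.
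\end{enumerate}
\end{lemm}

\begin{proof}
The conditions at the finite places define a fractional ideal $I$. Those at
infinity define the unit ball of the norm
$$
\|x\|=\max_{w\mid\infty}(|x|_w/r_w)^{1/[K_w:\bR]}
$$
on $K\otimes_\bQ\bR$. Let $\lambda_1\le\cdots\le\lambda_k$ be the successive
minima of $I$. Minkowski's second theorem and the product formula give
$$
\lambda_1\cdots\lambda_k\asymp\Delta_K^{1/2}/R,\qquad\lambda_1\ge R^{-1/k}.
$$
In a reduced basis of $I$, the $i$-th coordinate of $x$ is $O(\|x\|/\lambda_i)$.
This proves (3), and shows that
\begin{equation}
\label{eqn:count}
\#\Lambda(r)\ll\prod_{i=1}^k\max(1,1/\lambda_i).
\end{equation}
In the situation of (2), multiplying by a fixed integral basis of $F$ gives
$\lambda_k\ll1$, and the assertion follows from \eqref{eqn:count}.

Let $V,V'\subset K$ be $\bQ$-subspaces with $\dim V+\dim V'>k$. The products
$vv'$ span $K$, since otherwise $cV$ and $V'$ would be orthogonal for the trace
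form, for some $c\in K^*$. Let $\lambda_k'$ be the last minimum of $I^2$ for the
norm attached to $(r_w^2)$. It follows that
\begin{equation}
\label{eqn:minima}
\lambda_i\lambda_{k+1-i}\ge\lambda'_k\gg(\Delta_K^{1/2}/R^2)^{1/k}.
\end{equation}
Hence
$$
\max(1,1/\lambda_i)\max(1,1/\lambda_{k+1-i})\ll\max(R,R^2\Delta_K^{-1/2})^{1/k}.
$$
Multiplying over $i$ and using \eqref{eqn:count}, we obtain (1). If all $r_w=1$,
then $I=\cO_K$ and $\lambda'_k=\lambda_k$. The product over $i$ of the first
inequality in \eqref{eqn:minima} now gives $\lambda_k^k\ll\Delta_K$, which
is (4).
\end{proof}

Describing a field by a point with few coordinates, together with an
interpolation theorem, is the approach of \cite{EV}, \cite{Cou} and \cite{LOT}.
We combine it with the determinant method \cite{BP}, in its $p$-adic form
\cite{HB}.

\begin{prop}
\label{prop:spread}
For $R\ge1$, the number of spread closed points $P\in\bA^m_F$ with
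$H_{F(P)}(P)\le R$ is $O(R^{5m})$.
\end{prop}

\begin{proof}
By Northcott's theorem we may assume that $R$ is large.

{\em Step 1. Residue classes.} Given $P$, choose a nonzero maximal minor $\Phi$
of the Taylor matrix of its conjugates. Call a prime $\fp$ of $F$ {\em good} for
$P$ if, at all places above $\fp$, the conjugates are integral and $\Phi$ is a
unit. The conjugates and $\Phi$ lie in a field of degree at most $d!$ over $F$,
and have logarithmic height $O(\log R)$. So at most $c_0=O(1)$ primes of norm
greater than $R^{5/d}$ fail to be good. Fix $c_0+1$ primes with norm in
$(R^{5/d},2R^{5/d}]$. One of them is good for each $P$. It suffices to count the
$P$ for which a given one, say $\fp$ of norm $q$, is good.

Fix a place of $\bar F$ above $\fp$. The conjugates of $P$ reduce to a spread set
$\Sigma\subset\bA^m(\bar{\mathbb F}_q)$, stable under Frobenius. Their reductions
are distinct, so inertia fixes each of them. The number of possible $\Sigma$ is
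at most the number of effective zero-cycles of degree $d$ on
$\bA^m_{\mathbb F_q}$, which is $q^{dm}\ll R^{5m}$.

Fix $\Sigma$. Let $Z\subset\bar F^m$ be the set of conjugates of all those $P$
which reduce to $\Sigma$, and assume that it is nonempty. It is finite and Galois
stable, and its points are defined over a Galois extension $E/F$ unramified at
$\fp$. We have to show that $\#Z=O(1)$.

{\em Step 2. A determinant.} Let $h_j$ be the dimension of the space of functions
on $Z$ given by polynomials of degree at most $7mj$, and put
$A_j=h_1+\cdots+h_j$. Fix $i\ge1$. Choose $h_i$ monomials of degree at most $7mi$
and $h_i$ points of $Z$ such that the matrix $T$ of values is invertible. Then
\begin{equation}
\label{eqn:upper}
\hgt(\det T)\le h_i\log h_i+7mi\,h_i\,\frac{\log R}{df}.
\end{equation}

Let $w\mid\fp$ be a place of $E$. Let $\cO$ be the valuation ring of the maximal
unramified extension of $E_w$, with uniformizer $\varpi$. By Galois stability,
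$Z\subset\cO^m$ reduces to a spread set $\Sigma_w$. Let $J\subset\cO[z]$ be the
preimage of $I_{\Sigma_w}$, and let $t\le3mj$. By Lemma~\ref{lemm:spread} and
Nakayama's lemma, polynomials of degree at most $7mj$ surject onto $\cO[z]/J^t$.
Elements of $J^t$ take values in $\varpi^t\cO$ on $Z$. Thus $T$ is congruent
modulo $\varpi^t$ to a matrix over $\cO$ of rank at most $h_j$. Consequently, at
least $h_i-h_j$ elementary divisors of $T$ are divisible by $\varpi^t$. Summing
over $3m(j-1)<t\le3mj$ and $1\le j\le i$, we find
$$
\mathrm{ord}_w(\det T)\ge3m(ih_i-A_i).
$$
This holds for every $w\mid\fp$, so the product formula gives
\begin{equation}
\label{eqn:lower}
\hgt(\det T)\ge3m(ih_i-A_i)\frac{\log q}{f}\ge15m(ih_i-A_i)\frac{\log R}{df}.
\end{equation}

{\em Step 3. Growth of the Hilbert function.} We have
$\log h_i\le m\log(7mi+1)\ll i$. Comparing \eqref{eqn:upper} and
\eqref{eqn:lower}, we obtain for large $R$, uniformly in $i$,
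$$
1-\frac{A_i}{ih_i}\le\frac7{15}+O\Bigl(\frac1{\log R}\Bigr)\le\frac9{19}.
$$
Hence $h_i\le1.9A_i/i$, and so $(1-1.9/i)A_i\le A_{i-1}$ for $i\ge2$. Since
$A_1\le(7m+1)^m$, this yields $A_i\ll i^{1.9}$ and then $h_i\ll i^{0.9}$. For
$i=\#Z$, Lagrange interpolation gives $h_i=\#Z$. Therefore $\#Z\ll(\#Z)^{0.9}$,
and $\#Z$ is bounded.
\end{proof}

\begin{coro}
\label{coro:fields}
Every $K$ has a spread point $y\in K^m$. Let $\eta(K)$ be the least value of
$H_K(y)$ on such points. Then
$$
\eta(K)\ll\Delta_K\ll\eta(K)^{14m},\qquad
\#\{K\mid\eta(K)\le R\}\ll R^{5m}.
$$
\end{coro}

\begin{proof}
Write $y\in K^m$ in the basis of Lemma~\ref{lemm:box}(4). The embeddings of $K$
are linearly independent and spread sets exist. So some maximal minor of the
Taylor matrix is a nonzero polynomial, of bounded degree, in the rational
coordinates of $y$. It is nonzero at some integral point with bounded
coordinates, and there $H_K(y)\ll\Delta_K$.

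Conversely, let $y$ be spread. The monomials in $y$ of degree at most $7m$ span
$K$ over $F$, and lie in a box of size $O(H_K(y)^{7m})$. Since the box is
nonempty, Lemma~\ref{lemm:box}(2) gives $\Delta_K^{1/2}\ll H_K(y)^{7m}$. The last
assertion follows from Proposition~\ref{prop:spread}, because a spread point
generates $K$.
\end{proof}

\section{Adelic volumes}
\label{sect:volumes}

Let $X$ be of type $(e,l)$. Identify $U'=\ker\pi$ with an affine space by the
exponential map, and choose a polynomial section $\sigma$ of $\pi$. In the
coordinates $u=\sigma(y)u'$, the form $\omega=dy\wedge du'$ is an invariant
volume form on $U$. The dual section $\omega^{-1}$ of $-K_X$ is a wedge product
of vector fields tangent to the boundary. Thus
$$
\mathrm{div}(\omega^{-1})=\sum_\alpha\kappa_\alpha D_\alpha,\qquad
\kappa_\alpha\ge1,
$$
and $-K_X$ is big; see \cite[Lemma 2.4]{CT02} and \cite[Section 5]{HTT}. Fix a
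log resolution $\tilde X\ra X$ of the boundary which is an isomorphism over $U$.

Let $S$ be a sufficiently large finite set of places of $F$, including the
infinite ones. Outside $S$, all these data spread out with good reduction, and
the metric comes from the model. We write $w\mid S$ if the place $w$ of $K$ lies
above $S$. The number of such $w$ is bounded, and only finitely many local fields
$K_w$ occur among them as $K$ varies. Constants attached to these places are
therefore uniform in $K$.

The height on $U(K)$ extends to $U(\Ad_K)$ as the product of the functions
$\sH_w(u)=\|\omega^{-1}(u)\|_w^{-1}$. For $w\nmid S$ we have $\sH_w\ge1$, with
equality exactly on $U(\cO_w)$. For $w\mid S$ the function $\sH_w$ is bounded
away from zero. {\em When proving upper bounds} we replace it by
$\max(1,c\sH_w)$ for a small $c>0$. This changes the height by a bounded factor,
and ensures that $\sH_w\ge1$, with equality near the identity.

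The group $G$ acts on $X$ and on its model, and multiplies $\omega$ by a
character. Since $X(K_w)$ is compact, we obtain
\begin{equation}
\label{eqn:invariance}
\begin{aligned}
\sH_w(u\cdot g)&=\sH_w(u)&&\text{for }w\nmid S\text{ and }g\in G(\cO_w),\\
\sH_w(u\cdot g)&\asymp\sH_w(u)&&\text{for }w\mid S\text{ and $g$ in a fixed
compact set}.
\end{aligned}
\end{equation}

Put $\theta_w(u)=(1-1/q_w)^{-l}$ if $w\nmid S$ and $u\notin U(\cO_w)$, and
$\theta_w(u)=1$ otherwise. Define measures
$$
\mu_w=\theta_w|\omega|_w,\qquad\nu_w=\sH_w^{-1}\mu_w
$$
on $U(K_w)$, and let $\mu$ and $\nu$ be their products on $U(\Ad_K)$. The next
lemma is the usual computation of Igusa integrals, as in \cite{CT10}.

\begin{lemm}
\label{lemm:local}
There is a $\delta>0$ such that $\int\sH_w^\delta\,d\nu_w\ll1$ for $w\mid S$, and
such that for $w\nmid S$ there is a partition
$$
U(K_w)=U(\cO_w)\sqcup\bigsqcup_\alpha Y_{\alpha,w}\sqcup Y'_w
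$$
with $\sH_w=q_w^{\kappa_\alpha}$ on $Y_{\alpha,w}$ and
$$
\nu_w(Y_{\alpha,w})=q_w^{-1}+O(q_w^{-3/2}),\qquad
\int_{Y'_w}\sH_w^\delta\,d\nu_w\ll q_w^{-3/2}.
$$
Moreover, for each $j$ there is an $\alpha$ such that the subset of
$Y_{\alpha,w}$ on which $\pi_j$ is integral has $\nu_w$-measure $O(q_w^{-2})$.
\end{lemm}

\begin{proof}
For a boundary component $E$ of $\tilde X$, let $\kappa_E$ be its multiplicity in
the pullback of $\sum\kappa_\alpha D_\alpha$, and let $a_E$ be its discrepancy.
We have $a_E=0$ for the strict transforms $\tilde D_\alpha$, and $a_E\ge1$
otherwise. In local coordinates on $\tilde X$,
$$
\sH_w\asymp\prod_E|x_E|_w^{-\kappa_E},\qquad
\sH_w^{-1}|\omega|_w\asymp\prod_E|x_E|_w^{a_E}\,dx.
$$
For $w\nmid S$ these are equalities on each residue class. Choose $\delta$ with
$\delta\kappa_E\le1/4$ for all $E$. The assertion for $w\mid S$ follows by
compactness.

Let $w\nmid S$. Consider the points which have given intersection multiplicities
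$n_E$ with the boundary of $\tilde X$. A stratum of codimension $c$ has
$O(q_w^{\dim X-c})$ points over the residue field. So this set has
$\nu_w$-measure $O(q_w^{-\sum(1+a_E)n_E})$, and on it
$\sH_w=q_w^{\sum\kappa_En_E}$. Let $Y_{\alpha,w}$ be the set where
$n_{\tilde D_\alpha}=1$ and the other $n_E$ vanish. Its measure is given by the
Lang--Weil estimate, since $D_\alpha$ is geometrically irreducible. On the
remainder $Y'_w$ we have $\sum(1+a_E)n_E\ge2$. Summing
$q_w^{-\frac34\sum(1+a_E)n_E}$ over these $(n_E)$ gives $O(q_w^{-3/2})$.

Finally, a coordinate of $\pi_j$ is a nonconstant regular function on $U$, so it
has a pole along some $D_\alpha$. It can be integral at a point of $Y_{\alpha,w}$
only if that point reduces into a fixed proper closed subset of
$\tilde D_\alpha$. These points have measure $O(q_w^{-2})$.
\end{proof}

\begin{prop}
\label{prop:volume}
Let $B\ge2$ and $\epsilon>0$. Then
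\begin{equation}
\label{eqn:vol}
\mu\{\sH\le B\}\ll\Delta_K^\epsilon\,B\log(B)^{\rho-1}.
\end{equation}
Fix $j$ and $T\ge2$. The subset of $\{\sH\le B\}$ on which $\pi_j(u_w)$ is
integral for all $w\nmid S$ with $q_w>T$ has $\mu$-measure
$O_{K,T}(B\log(B)^{\rho-2})$.
\end{prop}

\begin{proof}
We use the logarithmic weighting familiar from mean values of multiplicative
functions \cite[Chapter 0]{HaTe}. Put
$$
\psi_w(x)=\int_{\sH_w\le x}\log\sH_w\,d\mu_w,
$$
which vanishes for $x<1$. We claim that $\sum_w\psi_w(x)\ll x$. For $\sH_w\le x$
we have $\sH_w\log\sH_w\ll x\sH_w^\delta$. So by Lemma~\ref{lemm:local} the
places $w\mid S$ and the sets $Y'_w$ contribute $O(x)$ in total. The sets
$Y_{\alpha,w}$ contribute
$$
\ll\sum_{q_w^{\kappa_\alpha}\le x}q_w^{\kappa_\alpha-1}\log q_w\ll x.
$$
Here we used Chebyshev's estimate, which is uniform in $K$ because
$\sum_{w\mid p}\log q_w\le k\log p$ for each rational prime $p$. This proves the
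claim.

Since $\mu_w\{\sH_w=1\}\gg1$, Fubini's theorem gives
$$
\int_{\sH\le B}\log\sH_w\,d\mu\ll\int_{\sH\le B}\psi_w(B/\sH)\,d\mu.
$$
Now integrate the identity $\log B=\log(B/\sH)+\sum_w\log\sH_w$ over
$\{\sH\le B\}$. With $\tau=1/\log B$, we get
\begin{equation}
\label{eqn:euler}
\log(B)\,\mu\{\sH\le B\}\ll\int_{\sH\le B}\frac B\sH\,d\mu
\ll B\prod_w\int\sH_w^{-\tau}\,d\nu_w.
\end{equation}
For $w\nmid S$ the local factor is at most
$1+\rho q_w^{-1-\tau}+O(q_w^{-3/2})$. The product is therefore
$O(\zeta_K(1+\tau)^\rho)$. The convexity bound \cite{Rad} gives
$\zeta_K(1+\tau)\ll\Delta_K^{\epsilon/\rho}/\tau$ for $0<\tau\le2$, and
\eqref{eqn:vol} follows.

For the second assertion, restrict the relevant $\mu_w$ to the set where $\pi_j$
is integral. This set contains $U(\cO_w)$, so \eqref{eqn:euler} remains valid. By
the last part of Lemma~\ref{lemm:local}, the product is now
$O_T(\zeta_K(1+\tau)^{\rho-1})$.
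\end{proof}

\begin{rema}
The logarithm saved in the second assertion is the analytic counterpart of the
fact that $-K_X$ is balanced with respect to the closure of the subgroup
$\ker\pi_j$; see \cite[Theorem 1]{HTT} and \cite[Section 7]{CT02}.
\end{rema}

\section{Counting points}
\label{sect:count}

For $y=(y_1,\ldots,y_l)\in(\Ad_K^e)^l$, let $r_{j,w}$ be the least element of
$q_w^{\bZ_{\ge0}}$ which is at least $\|y_j\|_w$. A {\em cell} $C$ is the set of
all $y$ for which the $r_{j,w}$ take given values. Put $r_j=(r_{j,w})_w$ and
$R_j=\prod_wr_{j,w}$. If $y\in C$ is $K$-rational, then $H_K(y_j)\le R_j$, and
the coordinates of $y_j$ lie in $\Lambda(r_j)$.

\begin{lemm}
\label{lemm:fiber}
There is a constant $c\ge1$, independent of $K$, such that for every cell $C$ and
every $K$-rational $y\in C$,
$$
\#\{u\in U(K)\mid\pi(u)=y,\ \sH(u)\le B\}\ll
\frac{\mu\{u\mid\pi(u)\in C,\ \sH(u)\le cB\}}{(R_1\cdots R_l)^e}.
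$$
\end{lemm}

\begin{proof}
For $z\in(\Ad_K^e)^l$, let $V(z,B)$ be the volume of
$\{\sH\le B\}\cap\pi^{-1}(z)$ for the measure $\prod_w|du'|_w$.

Put $\Omega_w=U'(\cO_w)$ for $w\nmid S$. For $w\mid S$, fix a compact
neighborhood $\Omega_w$ of the identity in $U'(K_w)$ such that all coordinates on
$\Omega_w\Omega_w^{-1}$ have absolute value less than one. The set
$\Omega=\prod_w\Omega_w$ has volume $\gg1$. By the product formula,
$\Omega\Omega^{-1}$ meets $U'(K)$ only in the identity. So the sets $u\Omega$,
for the points $u$ being counted, are disjoint. By \eqref{eqn:invariance}, the
number of these points is $O(V(y,c_1B))$ for some constant $c_1$.

Let $z\in C$. For each $w$ and $j$ we move $y_{j,w}$ to $z_{j,w}$, as follows. If
$r_{j,w}=1$, both vectors have norm at most one, and we translate. Otherwise
their norms are equal, or within a factor two when $w$ is infinite. We then use
an element of $\GL_e(\cO_w)$, respectively of a fixed compact subset of
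$\GL_e(K_w)$. Lifting the translations by $\sigma$, we obtain $g\in G(\Ad_K)$, as
in \eqref{eqn:invariance}, which maps $\pi^{-1}(y)$ onto $\pi^{-1}(z)$. It scales
the measure on the fibers by the module of a character of $G$, and this factor is
$\asymp1$. Hence $V(y,c_1B)\ll V(z,cB)$. Averaging over $z$ gives
$$
V(y,c_1B)\ll\frac1{\vol(C)}\int_CV(z,cB)\,dz.
$$
Finally,
$$
\vol(C)\gg(R_1\cdots R_l)^e\prod_w(1-1/q_w)^l,
$$
where the product runs over those $w\nmid S$ for which some $r_{j,w}>1$. At such
a place, $\pi(u)\in C$ implies $u_w\notin U(\cO_w)$. The last product is thus
compensated by the weights $\theta_w$ in the definition of $\mu$.
\end{proof}

Let $\sN_K(B)$ be the number of general $u\in U(K)$ with $\sH(u)\le B$.

\begin{prop}
\label{prop:uniform}
Assume {\rm (A)} or {\rm (B)}. There are numbers $\xi_K$ with
$\sum_K\xi_K<\infty$ such that
$$
\sN_K(B)\le\xi_K\,B\log(B)^{\rho-1}
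$$
for all $K$ and all $B\ge2$.
\end{prop}

\begin{proof}
Let $C$ be a cell containing $y=\pi(u)$ for some general $u\in U(K)$. We will
bound the number of $K$-points of $C$ by $O(\phi_K(R_1\cdots R_l)^e)$, with
$\phi_K$ independent of $C$. Since the cells are disjoint,
Lemma~\ref{lemm:fiber} and \eqref{eqn:vol} then give
$$
\sN_K(B)\ll\phi_K\Delta_K^\epsilon\,B\log(B)^{\rho-1}.
$$

{\em Case {\rm (A)}.} Put $s=\lceil m/e\rceil$, so that $s\le l$. Renumber so
that $R_1\le\cdots\le R_l$. Any $m$ coordinates of $(y_1,\ldots,y_s)$ form a
spread point of height at most $R_s^s$. Thus $R_j\ge\eta(K)^{1/s}$ for $j\ge s$.
We also have $\Delta_K^{1/2}\gg\eta(K)^{1/2}$, by Corollary~\ref{coro:fields}.
Applying Lemma~\ref{lemm:box}(1) to each coordinate, we see that we may take
$$
\phi_K=\eta(K)^{-\gamma},\qquad\gamma=\frac{e(l-s+1)}{2\max(s,2)}.
$$
If $s=1$, then $\gamma=el/4>5m$. If $s\ge2$, then $e(s-1)<m$ gives
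$e(l-s+1)>20ms-m>10ms$, so again $\gamma>5m$. By Corollary~\ref{coro:fields} and
dyadic summation,
$$
\sum_K\phi_K\Delta_K^\epsilon\ll\sum_K\eta(K)^{14m\epsilon-\gamma}<\infty
$$
for small $\epsilon$.

{\em Case {\rm (B)}.} The conjugates of $y_j$ are affinely independent. So $1$
and the coordinates of $y_j$ span $K$ over $F$, and they lie in $\Lambda(r_j)$.
By Lemma~\ref{lemm:box}(2) we may take $\phi_K=\Delta_K^{-el/2}$. Schmidt proved
that there are $O(Y^{(d+2)/4})$ fields $K$ with $\Delta_K\le Y$ \cite{Sch95b}.
Since $el/2>(d+2)/4$, the sum converges for small $\epsilon$.
\end{proof}

\begin{lemm}
\label{lemm:special}
Fix $K$. The number of $u\in U(K)$ with $\sH(u)\le B$ which are not general is
$o(B\log(B)^{\rho-1})$, as $B\ra\infty$.
\end{lemm}

\begin{proof}
The conditions of Definition~\ref{defi:general} involve only $\pi(u)$. So there
is a nonzero polynomial on $(\bA^{el})^d$ which vanishes on the tuple of
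conjugates of $\pi(u)$ whenever $u$ is not general. By the linear independence of
embeddings, it defines a nonzero polynomial function of bounded degree on the
$\bQ$-vector space $K^{el}$.

Fix $T\ge2$, and consider a cell with all $R_j\ge T$. By
Lemma~\ref{lemm:box}(3), its $K$-points lie in a product of intervals of
integers, with $ek$ sides of length $\asymp R_j^{1/k}$ for each $j$. By the
Schwartz--Zippel lemma, our polynomial vanishes at
$O(T^{-1/k}(R_1\cdots R_l)^e)$ of them. By Lemma~\ref{lemm:fiber} and
\eqref{eqn:vol}, these cells contribute $O_K(T^{-1/k}B\log(B)^{\rho-1})$ points.

Any other cell has $R_j<T$ for some $j$. On it, $y_j$ is integral at all $w$ with
$q_w>T$. It has $O((R_1\cdots R_l)^e)$ points over $K$. By
Lemma~\ref{lemm:fiber} and the second part of Proposition~\ref{prop:volume},
these cells contribute $O_{K,T}(B\log(B)^{\rho-2})$ points. Now let $B\ra\infty$,
and then $T\ra\infty$.
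\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
We return to the given metric. By \cite[Theorem 1]{TTT}, Manin's conjecture holds
on the open orbit, with Peyre's constant and for any adelic metric on $-K_X$, for
every smooth projective equivariant compactification of a unipotent group over a
number field. For flag varieties this is classical \cite{FMT},
\cite[Section 6]{Pey95}, and for vector groups it is due to \cite{CT02}. Applied
to $X_K$, it reads
$$
\#\{u\in U(K)\mid\sH(u)\le B\}\sim c(X_K)B\log(B)^{\rho-1},\qquad c(X_K)>0.
$$
By Lemma~\ref{lemm:special}, the same formula holds for $\sN_K(B)$. In
particular, $c(X_K)\le\xi_K$.

A closed point in $W$ with residue field $K$ corresponds to exactly $\#\Aut(K/F)$
general points of $U(K)$. The counting function of the theorem is therefore
$$
\sum_{K\in\cK}\frac{\sN_K(B)}{\#\Aut(K/F)}.
$$
Divide by $B\log(B)^{\rho-1}$. By Proposition~\ref{prop:uniform} and dominated
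convergence, we may pass to the limit term by term.
\end{proof}

\begin{rema}
For $d=2$, condition (B) reads $el\ge3$. It cannot be weakened, since the sum of
Peyre's constants diverges for $\bP^2$ and for $\bP^1\times\bP^1$ over $\bQ$
\cite[Theorem 1.2]{BDLPR}. Five split flag varieties of dimension at least three
are not covered: the quadric threefold, the adjoint variety of $\mathsf G_2$, and
the full flag varieties of $\mathsf A_2$, $\mathsf B_2$ and $\mathsf G_2$.
\end{rema}

\begin{rema}
For large $d$, the problem is tied to the enumeration of number fields.
Schanuel's formula gives $c(\bP^n_K)\gg\Delta_K^{-(n+1)/2}$. So the mere
convergence of $\sum_Kc(\bP^n_K)$ implies that there are $O(Y^{(n+1)/2})$ fields
with $\Delta_K\le Y$. The exponent in \cite{LOT} is $O(\log(d)^2)$, and
Corollary~\ref{coro:fields} gives $5m$. An extension of
Theorem~\ref{theo:flag}(2) to $n=o(\log d)$ would improve the order of magnitude
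of both.
\end{rema}

\end{document}
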